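\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{prob}{Open Problem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\title{A Local Limit Principle for Random Height Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit shape of a random height function determines its
local statistics, for periodic, convex, nearest-neighbor models on $\Z^2$
with bounded integer increments. At every point where the limit shape is
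differentiable and has a rough tilt, the increments converge to the ergodic
Gibbs measure of that tilt. (All but finitely many non-extremal tilts are
rough.) The boundary conditions are arbitrary, and there is no averaging over
position. For domino tilings this is the last conjecture of Cohn, Kenyon, and
Propp, whose analogue for lozenges was proved by Aggarwal. Our argument uses
no exact solution, and it applies equally to integer Lipschitz functions and
to restricted solid-on-solid models at any temperature. It rests on a
Liouville theorem: there is only one gradient Gibbs measure with a given
rough tilt at infinity, even if no translation invariance is assumed.
\end{abstract}

\maketitle

\begin{quote}
\textit{How likely are particular microscopic configurations of atoms to
occur as sub-configurations of a larger system?}
\begin{flushright}
S.~Sheffield, 2005
\end{flushright}
\end{quote}

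\section{Introduction}

\subsection{Description of results}

A \emph{height function} assigns an integer to each vertex of a region in the
square grid, subject to bounds on the differences between neighboring values.
Domino tilings and square ice configurations can be encoded in this way.
Cohn, Kenyon, and Propp \cite{CKP} showed that the height function of a
random domino tiling of a large region is close to a deterministic limit
shape, which maximizes an entropy integral. They then asked what an observer
standing at one site would see. Their last conjecture
\cite[Conjecture~13.5]{CKP} is that the answer depends only on the tilt $u$
of the limit shape at that site. If $u$ is not extremal, the nearby tiles
should look like a sample from a particular translation-invariant measure
$\mu_u$.

Sheffield \cite{S} extended the limit shape theorem to periodic convex
models, and showed that in two dimensions each non-extremal tilt carries
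exactly one ergodic Gibbs measure. The conjecture therefore makes sense for
all of these models, and his results describe the statistics averaged over a
macroscopic patch. At a prescribed site, it has been proved for dimer models
in various special domains (see, for example, \cite{K,CJY,Go,BBG}). Aggarwal
\cite{A} proved it for lozenge tilings of arbitrary domains, and his is the
closest earlier theorem to ours.

These proofs rely on exact formulas. Aggarwal's compares the tiling with
non-intersecting random walks whose correlation kernel is explicit, and it
uses the regularity of the known surface tension. For most height functions
neither ingredient is available.

We show that neither is needed. \emph{In every periodic convex model with
bounded increments, the local statistics converge to $\mu_u$ at every point
where the limit shape has a rough tilt $u$.} Here ``rough'' means that
heights under $\mu_u$ are delocalized. All but finitely many non-extremal
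tilts are rough, and for dominos and square ice all of them are.

We also prove two supporting results. The first (Theorem~\ref{tilt}) says
that if the boundary heights of a square are close to a plane, then the tilt
of that plane is seen near the center at every smaller scale. The second
(Theorem~\ref{liouville}) says that $\mu_u$ is the only gradient Gibbs measure
whose samples have tilt $u$ at infinity. It is an analogue, for tilted
surfaces, of the Aizenman--Higuchi theorem for the planar Ising model
\cite{Ai,Hi}.

\subsection{Interpretation}

The general definitions are in Subsections~\ref{hfsec} and~\ref{gibbssec}.
Here is what they give in three examples.

For \emph{domino tilings}, subtract the height function of a brickwork tiling
from the usual height function and divide by $4$. Each increment then takes
one of two consecutive values, and the model is invariant under
color-preserving translations. A tilt $(s,t)$ in the notation of \cite{CKP}
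becomes $u=((s-2)/4,t/4)$. When $|s|+|t|<2$ we have $-1<u\cdot(1,1)<0$, so
$u$ is rough by fact (S1) below. The ergodic measure $\mu_{s,t}$ of
\cite{CKP} is our $\mu_u$. Thus Theorem~\ref{main} contains Conjecture~13.5
of \cite{CKP}, and with it Conjectures~13.1 and~13.2.

For \emph{square ice}, the usual height function changes by $\pm1$ along each
edge. After we subtract $x_1+x_2$ and divide by $2$, the model is invariant
under all translations and the non-extremal tilts form the square $(-1,0)^2$.
Again they are all rough.

Finally, give an increment $k$ the weight $e^{-\beta V(k)}$, where $\beta>0$,
the function $V$ is convex, and $|k|\le M$. The choices $V(k)=0$, $|k|$, and
$k^2$ give uniform \emph{Lipschitz functions}, the \emph{restricted
solid-on-solid model}, and a truncated discrete Gaussian model. No formula is
known for their surface tensions or for their measures $\mu_u$.
Theorem~\ref{main} applies to them for every $\beta$ and $M$, at every tilt in
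$(-M,M)^2\setminus\Z^2$.

\subsection{Sketch of proof and statement of the main theorem}

In the following statement $\cL$ is the period lattice of the model.

\begin{thm}\label{main}
Fix a model as in Subsection~\ref{hfsec}. Let $h_n$ be random height functions
on finite regions with arbitrary boundary heights. Suppose that
$n^{-1}h_n(\lfloor n\,\cdot\rfloor)$ converges in probability to a function
$f$, uniformly on a neighborhood of a point $z$ contained in the interiors of
the rescaled regions. Suppose that $f$ is differentiable at $z$ and that
$u=\nabla f(z)$ is a rough tilt. Then for every sequence $x_n\in\cL$ with
$x_n/n\to z$, the increments of $h_n(x_n+\cdot)$ converge in distribution to
$\mu_u$.
\end{thm}

The convergence to $f$ assumed here is the conclusion of the variational
principle \cite{CKP,S}.

Theorem~\ref{tilt} shows that any local limit has tilt $u$ at infinity, so the
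task is to prove that such a measure is translation invariant. A translation
changes distant boundary heights by a bounded amount. If the heights are
delocalized, the increments near the origin cannot detect such a change. The
difficulty is to exclude a \emph{localized} limit, in which the surface is
pinned near an exceptional site.

We do this in two steps. A percolation argument shows that exceptional sites
make up a negligible fraction of every large connected set
(Section~\ref{percsec}). We then observe the surface through strong Gaussian
noise and try to infer the height at the origin (Section~\ref{noisesec}). The
influence of the observations is spread over connected sets, so the inference
hardly notices a translation. Consequently a surface that is localized at one
site is equally localized at all sites, which contradicts roughness.

Several tools come from earlier work. The reflections of
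Section~\ref{combsec} are Sheffield's cluster swaps \cite{S}. Laslier
\cite{La} proved, by a different method, that local limits of lozenge tilings
are insensitive to bounded changes of boundary heights. Section~\ref{percsec}
adapts the counting argument of Burton and Keane \cite{BK} and the
non-coexistence arguments of planar percolation; the symmetric case of
Proposition~\ref{trif} is close to a theorem of Glazman, Harel, and Zelesko
\cite{GHZ}. Statistical reconstruction was related to integer-valued surfaces,
in another way, by Garban and Sep\'ulveda \cite{GS}. The proof of
Theorem~\ref{tilt} is modeled on the comparisons with planes used in planar
regularity theory \cite{Sa,DS}.

\subsection{Height functions}\label{hfsec}

A \emph{model} is a family of convex functions
$V_{xy}:\Z\to\R\cup\{\infty\}$, indexed by the oriented edges of $\Z^2$, with
$V_{yx}(k)=V_{xy}(-k)$. We require $V_{xy}$ to be finite exactly on a finite
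interval $[-D_{yx},D_{xy}]$, and the family to be invariant under a sublattice
$\cL$ of finite index. Put $\kappa=\max|D_{xy}|$. A \emph{height function} is
an integer-valued function with $h(y)-h(x)\le D_{xy}$ on every oriented edge.
Its \emph{weight} is the product of $\exp(-V_{xy}(h(y)-h(x)))$ over the
unoriented edges. A random height function with given boundary heights is
chosen with probability proportional to its weight.

A tilt $p\in\R^2$ is \emph{non-extremal} if there are a number $s>0$ and a
real function $\phi_p$, with $\phi_p(x)-p\cdot x$ periodic under $\cL$, such
that $\phi_p(y)-\phi_p(x)\le D_{xy}-s$ on every oriented edge. We assume that
the set $\cN$ of these tilts is not empty. By linear programming duality,
$\cN$ is the open polygon given by the inequalities $p\cdot w<\sum D_{xy}$,
one for each simple oriented cycle in the graph $\Z^2/\cL$, where $w\in\cL$ is
the displacement of the cycle. Along a path of length $n$ from $x$ to $y$,
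\begin{equation}\label{slack}
\sum D\ \ge\ \phi_p(y)-\phi_p(x)+sn .
\end{equation}
The constants can be taken uniform on compact subsets of $\cN$.

We fix $u\in\cN$ for the rest of the paper, and $s$ refers to $\phi_u$. Write
$B_r(x)$ for the square of sup norm radius $r$ about $x$, and $B_r=B_r(0)$.
Put $\tau_vh(x)=h(x+v)$. A function on $B_r(x)$, or on its boundary, is
\emph{$\eps$-flat} if the oscillation of $h(z)-u\cdot z$ there is at most
$\eps r$. The letters $c$ and $C$ denote positive constants that may change,
and we omit integer parts where they do not matter.

We use three elementary facts. In the first, a \emph{form} is a function
$\alpha$ on oriented edges with $\alpha_{yx}=-\alpha_{xy}$.

\smallskip
\emph{Extension.} Let $\alpha$ be an integer form. Values prescribed at some
vertices extend to a real solution of $h(y)-h(x)+\alpha_{xy}\le D_{xy}$ if and
only if $\sum(D-\alpha)$ is non-negative on every simple cycle, and is at least
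the prescribed increment on every simple path between two prescribed vertices.
The integer part of a solution is a solution.

\smallskip
\emph{Pushing.} Let $D(x,z)$ be the least sum of $D$ along a path from $x$ to
$z$. Replacing $h(z)$ by $\min(h(z),h(x)-M+D(x,z))$ \emph{pushes $h$ down} by
$M$ at $x$, and lowers no height by more than $M$. If $\rho$ is large, $h$ is
$(s/2)$-flat on $B_\rho(x)$, and $M\le s\rho/4$, then by \eqref{slack} only the
interior of $B_\rho(x)$ is affected. One can push up in the same way.

\smallskip
\emph{Monotonicity.} By the FKG and Holley inequalities, a random height
function is positively associated and is stochastically increasing in any
heights that are held fixed. This stays true if the weight is multiplied by
$\prod_x\exp(-t(h(x)-y(x))^2/2)$, and the law is then increasing in $y$ as
well. If two sets of such data differ everywhere by at most an integer $K$,
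the samples can be coupled to differ by at most $K$. (Run the two heat-bath
chains with common random numbers.)

\subsection{Gibbs measures}\label{gibbssec}

For a square $B$, let $\gamma_B(\cdot\,|\,h)$ be the law obtained by
resampling $h$ in the interior of $B$. A \emph{Gibbs measure} is a probability
measure on height functions on $\Z^2$ that is preserved by every $\gamma_B$. A
\emph{gradient Gibbs measure} is the same thing for height functions modulo
additive constants. It is \emph{smooth} if it is the image of a Gibbs measure,
and \emph{rough} otherwise. Measures of either kind are mixtures of extremal
ones. An extremal measure is tail trivial, and it is almost surely the limit of
$\gamma_B(\cdot\,|\,h)$ as $B$ increases to $\Z^2$.

We take the following from \cite[Chapters~6--9]{S}; for (S2) see also
\cite{LT}.

\begin{itemize}
\item[(S1)] For each $p\in\cN$ there is exactly one $\cL$-ergodic gradient
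Gibbs measure $\mu_p$ with mean tilt $p$, and it is extremal. It is rough
unless $p\cdot v\in\Z$ for all $v\in\cL$.
\item[(S2)] There is a strictly convex function $\sigma$ on $\cN$ with the
following property. If admissible boundary heights on a square of side $n$ are
within $\eps n$ of a plane of tilt $p$, their extensions have total weight
$\exp(-n^2(\sigma(p)+o(1)))$. The error tends to $0$ as $\eps\to0$ and
$n\to\infty$, uniformly for $p$ in compact subsets of $\cN$.
\end{itemize}

We call $p\in\cN$ a \emph{rough tilt} if $\mu_p$ is rough.

If $L\Z^2\subset\cL$ and $p_L\in\cN\cap L^{-1}\Z^2$, the \emph{torus measure}
of tilt $p_L$ is the weighted measure on height functions, modulo constants,
that satisfy $h(x+v)=h(x)+p_L\cdot v$ for $v\in L\Z^2$.

\begin{lem}\label{torus}
The torus measures converge to $\mu_p$ when $L\to\infty$ and $p_L\to p\in\cN$.
The measure $\mu_p$ is continuous in $p$, and it is positively associated once
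one height is set equal to $0$. With constants independent of $p$,
\begin{equation}\label{azuma}
\mu_p\bigl(|h(y)-h(x)-p\cdot(y-x)|\ge\lambda+C\bigr)\le2e^{-c\lambda^2/|y-x|}.
\end{equation}
If $N$ is large and $b$ is $\eps$-flat on $\p B_N$, then a sample from
$\gamma_{B_N}(\cdot\,|\,b)$ is $4\eps$-flat on $B_N$ with probability at least
$1-e^{-c(\eps)N}$.
\end{lem}

\begin{proof}
On the torus, set $h(x)=0$ and reveal the heights along a shortest path to
$y$, as in \cite{CEP}. By monotonicity each step changes the conditional mean
of $h(y)$ by at most $2\kappa$, so Azuma's inequality gives \eqref{azuma}
there. Any limit of the torus measures is thus an invariant gradient Gibbs
measure under which $h(x)=p\cdot x+o(|x|)$. All its ergodic components have
tilt $p$, so it is $\mu_p$. The same argument gives continuity, and positive
association passes to the limit.

By \eqref{azuma}, there are $\eps$-flat boundary heights whose random
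extension is $\eps$-flat with probability at least $1-e^{-c(\eps)N}$.
Monotonicity now gives the last claim.
\end{proof}

\subsection{The local limit principle}

Let $\cG_u$ be the set of gradient Gibbs measures under which
$h(x)-h(0)=u\cdot x+o(|x|)$ almost surely. These are our two supporting
results.

\begin{thm}\label{tilt}
For every $u\in\cN$ and $\eta>0$ there are $\eps,c>0$ such that, whenever $b$
is $\eps$-flat on $\p B_N(x)$ and $r\le\eps N$,
$$
\gamma_{B_N(x)}\bigl(h\text{ is not $\eta$-flat on }B_r(x)\,\big|\,b\bigr)
\le c^{-1}e^{-cr}.
$$
\end{thm}

\begin{thm}\label{liouville}
If $u$ is a rough tilt, then $\cG_u=\{\mu_u\}$.
\end{thm}

Theorem~\ref{tilt} is proved in Sections~\ref{defectsec} and~\ref{tiltsec},
without using Theorem~\ref{liouville}. Until then we need only the following
two consequences of it.

\begin{itemize}
\item[(F1)] For each $\eta>0$ there is $c>0$ such that
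$\nu(h\text{ is not $\eta$-flat on }B_r(x))\le c^{-1}e^{-cr}$ for all
$\nu\in\cG_u$, all $x$, and all $r$. Hence $\cG_u$ is compact.
\item[(F2)] If $N_n\to\infty$ and $b_n$ is $\eps_n$-flat on $\p B_{N_n}(x)$
with $\eps_n\to0$, then every limit point of
$\gamma_{B_{N_n}(x)}(\cdot\,|\,b_n)$ lies in $\cG_u$.
\end{itemize}

The set $\cG_u$ is invariant under $\cL$ and contains almost every extremal
component of each of its members. By (S1), its only $\cL$-invariant member is
$\mu_u$.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $f$ is differentiable at $z$, we can choose $N_n\to\infty$ and
$\eps_n\to0$ so that $h_n$ is $\eps_n$-flat on $\p B_{N_n}(x_n)$ with
probability tending to $1$. Condition on those boundary heights, and apply (F2)
and Theorem~\ref{liouville}.
\end{proof}

\section{Combinatorial Results on Height Functions}\label{combsec}

\subsection{Reflections}

Let $h_1,h_2$ be independent random height functions and put $\psi=h_1-h_2$.
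Given $h_1+h_2$, the increment $j$ of $\psi$ on an edge $e$ has a fixed parity.
The product of the two weights on $e$ is an even function $W_e(j)$, and by
convexity it does not increase with $|j|$. We can therefore attach to $e$ a
random \emph{bound} $m_e\in[|j|,2\kappa]$ of the same parity, giving the value
$m$ the weight $W_e(m)-W_e(m+2)$. Given the sum and the bounds, $\psi$ is
uniform among the functions with the right boundary values and parities whose
increments are at most $m_e$ in absolute value.

For an integer $\ell$, call an edge $e=xy$ \emph{$\ell$-free} if
$|\psi(x)+\psi(y)-2\ell|\le m_e$. The components of the graph formed by the
other edges are the \emph{$\ell$-clusters}. An edge is $\ell$-free whenever
$\ell$ lies weakly between $\psi(x)$ and $\psi(y)$, so $\psi-\ell$ has constant
sign on each $\ell$-cluster. To \emph{reflect} a union of $\ell$-clusters is to
replace $\psi$ by $2\ell-\psi$ on it, that is, to replace $(h_1,h_2)$ by
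$(h_2+\ell,h_1-\ell)$. This preserves the sum, the bounds, the weight, and the
$\ell$-clusters.

For a rectangle $R$, let $Z_R(b)$ be the total weight of the height functions
on $R$ that equal $b$ on $\p R$, counting the edges of $\p R$ as well.

\begin{lem}\label{tworef}
Let $h_1,h_2$ have boundary heights $b_1,b_2$ on $\p R$, and fix $U\subset\p R$
and $k\in\Z$. Consider the event that there is a set $T\subset R$ with
$T\cap\p R=U$ such that $\psi(x)>k\ge\psi(y)$ for every edge $xy$ of $R$ with
$x\notin T$ and $y\in T$. Its probability is at most
$$
\frac{Z_R(b_1+\one_U)}{Z_R(b_1)}\cdot\frac{Z_R(b_2-\one_U)}{Z_R(b_2)}.
$$
\end{lem}

\begin{proof}
Put $\ell=k+1$. Reflect all $\ell$-clusters that miss $\p R\setminus U$, and
then all $(\ell+1)$-clusters that miss $\p R\setminus U$. Each step is an
involution, so the composite is injective and preserves weight.

The edges $xy$ in the statement are $\ell$-free, so the first step reflects all
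of $T$. We claim that they are then $(\ell+1)$-free. If $x$ was reflected, the
new values at $x$ and $y$ lie on opposite sides of $\ell+1$. If it was not, we
need $|j-2|\le m_e$, where $j=\psi(x)-\psi(y)$, and this holds because
$1\le j\le m_e$. So the second step also reflects all of $T$. The net effect on
$\p R$ is to add $2$ to $\psi$ on $U$.
\end{proof}

\subsection{A convexity inequality}

Consider a square with fixed boundary heights, or a torus with a fixed tilt and
one fixed height. For an integer form $\alpha$, put
$$
Z(\alpha)=\sum_h\prod_{xy}\exp\bigl(-V_{xy}(h(y)-h(x)+\alpha_{xy})\bigr).
$$
For $n=2$ the next lemma follows from the discrete Pr\'ekopa--Leindler
inequality of Klartag and Lehec \cite{KL}. Our proof adapts the entropy
argument of \cite{GRST}.

\begin{lem}\label{convex}
If $\alpha_1+\dots+\alpha_n=0$, then $Z(\alpha_1)\cdots Z(\alpha_n)\le Z(0)^n$.
\end{lem}

\begin{proof}
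Given $h_1,\dots,h_n$, let $g_j=\lfloor(h_1+\dots+h_n+j)/n\rfloor$ for
$0\le j<n$. On each edge, the increments of the $g_j$ differ from one another by
at most $1$ and have the same sum as the numbers $\nabla h_i+\alpha_i$. By
convexity, the product of the weights of the $g_j$ is at least the product of
the terms contributed by the $h_i$ to the $Z(\alpha_i)$.

It is therefore enough to prove the following for finitely supported functions
$F_i,G_j\ge0$ on $\Z^m$: if
$\prod_iF_i(x_i)\le\prod_jG_j(\lfloor(x_1+\dots+x_n+j)/n\rfloor)$ always holds,
then $\prod_i\sum F_i\le\prod_j\sum G_j$. Summing out one coordinate at a time
reduces this to $m=1$.

Let $X_i$ be the non-decreasing function on $(0,1)$ whose law is proportional
to $F_i$, and let $Y_j=\lfloor(X_1+\dots+X_n+j)/n\rfloor$. Writing $H$ for
entropy,
$$
\log\sum F_i=\E\log F_i(X_i)+H(X_i),\qquad
\log\sum G_j\ge\E\log G_j(Y_j)+H(Y_j).
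$$
So we must show that $\sum H(X_i)\le\sum H(Y_j)$. List the unit jumps of all
the $X_i$, together with $n$ copies each of $0$ and $1$, as
$t_1\le\dots\le t_{M+n}$. Each entropy sum comes from a matching of the left
endpoints $t_1,\dots,t_M$ with the right endpoints $t_{n+1},\dots,t_{M+n}$, an
interval of length $\lambda$ contributing $-\lambda\log\lambda$. The $Y_j$ jump
in rotation, so they match $t_a$ with $t_{a+n}$. This matching is best, because
by concavity exchanging the right endpoints of two nested intervals cannot
decrease the sum.
\end{proof}

Treating a vertex $x$ as a boundary vertex and taking
$\alpha_1=-\alpha_2=\nabla\one_x$, we see that the law of $h(x)$ is log-concave
in a finite region. The same is then true under an extremal Gibbs measure, so
its heights are integrable.

\subsection{Delocalized measures}

Let $a_\rho(x)=\max_j\gamma_{B_\rho(x)}(h(x)=j\,|\,h)$. This is a local function
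of the increments of $h$. Its mean under a gradient Gibbs measure does not
increase with $\rho$.

\begin{lem}\label{dichotomy}
Let $\nu\in\cG_u$ be extremal and let $x\in\Z^2$. If $\nu(a_\rho(x))$ tends to
$0$ as $\rho\to\infty$, then $\nu=\mu_u$. Otherwise $\nu$ is smooth.
\end{lem}

\begin{proof}
Suppose the limit is $0$. Fix $v\in\cL$ and $r$, and put $K=\kappa|v|_1$. Sample
$h$ from $\nu$, and resample $\tau_vh$ and $h$ independently in $B_\rho(x)$ to
get $h_1$ and $h_2$. Then $|\psi|\le K$ on $\p B_\rho(x)$, while
$|\psi(x)|\to\infty$ in probability. So one of the events ``$\psi>K$ on
$B_r(x)$'' and ``$\psi<-K$ on $B_r(x)$'' has probability at least $1/2-o(1)$.
Say it is the first.

Let $A$ be the event that no $K$-cluster joins $B_r(x)$ to $\p B_\rho(x)$.
Reflecting all $K$-clusters that miss $\p B_\rho(x)$ preserves $A$ and the
measure. The event $A$ contains the event ``$\psi>K$ on $B_r(x)$'' and its
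reflection, which are disjoint, so $\PP(A)\ge1-o(1)$. On $A$ the reflection
exchanges the increments of $h_1$ and $h_2$ in $B_r(x)$. Hence $\nu$ is
$\cL$-invariant, and $\nu=\mu_u$.

Suppose instead that the limit is positive. Let $j_\rho(h)$ be the least
maximizer in the definition of $a_\rho(x)$. The law of $h-j_\rho(h)$ is
preserved by $\gamma_{B_\rho(x)}$, and it gives the height $0$ at $x$
probability $\nu(a_\rho(x))$. A vague limit of these laws is a non-zero multiple
of a Gibbs measure. Its image modulo constants is at most $\nu$, so by
extremality it is a multiple of $\nu$.
\end{proof}

From here to the end of Section~\ref{noisesec}, $u$ is a rough tilt. By
Lemma~\ref{dichotomy}, $\mu_u(a_\rho(x))\to0$. Averages of translates of members
of $\cG_u$ over large squares can converge only to $\mu_u$, so
\begin{equation}\label{average}
\lim_{\rho\to\infty}\ \limsup_{L\to\infty}\ \sup_{\nu\in\cG_u,\ z\in\Z^2}\
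\frac1{L^2}\sum_{x\in B_L(z)}\nu(a_\rho(x))=0 .
\end{equation}

\section{Percolation Results on Smooth Measures}\label{percsec}

A \emph{trifurcation} of a set $P\subset\Z^2$ is a finite connected set
$X\subset P$ such that at least three infinite components of $P\setminus X$ are
adjacent to $X$.

\begin{prop}\label{trif}
Let $\nu$ be an extremal Gibbs measure whose image modulo constants lies in
$\cG_u$, and let $h,h'$ be independent samples. There are $v\in\cL$ and $k\in\Z$
such that $\{\tau_vh'-h\ge k\}$ has a trifurcation with positive probability.
\end{prop}

\begin{proof}
The pair $(h,h')$ is tail trivial, and $\psi=\tau_vh'-h$ is positively
associated. Call a vertex \emph{plus} if $\psi\ge k$ there, and \emph{minus}
otherwise. Plus paths use lattice edges, while minus paths may also use
diagonals.

\smallskip
\emph{Step 1: making the plus vertices percolate.}
If $\{h'-h\ge1\}$ has an infinite component, take $v=0$ and $k=1$. We call this
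the symmetric case.

Otherwise take $k=\lfloor u\cdot v\rfloor+1$. We claim that for some $v$ there
is an infinite plus cluster. If there is none, reveal the exterior of a large
square and the plus clusters attached to it, together with their neighbors. The
region that remains has $\psi<k$ on its boundary. By monotonicity, $\tau_vh$ is
stochastically at most $h+\lfloor u\cdot v\rfloor$. If this holds for both $v$
and $-v$, then $u\cdot v$ is an integer and the two laws are equal. If it holds
for all $v$, then the increments have law $\mu_u$, which contradicts roughness.

Put $K=\kappa|v|_1$. Since $h'(x)-h(x)$ is symmetric, $\PP(\psi(x)\le K)\ge1/2$.
By (F1), we can push $h$ up at $x$ by any fixed amount within a bounded square,
except on an event of probability at most $1/4$. Hence
\begin{equation}\label{minusbox}
\PP\bigl(B_r(x)\text{ is all minus}\bigr)\ge c(r)>0\qquad\text{for all }x .
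\end{equation}

\smallskip
\emph{Step 2: arms.}
An \emph{arm} from an arc $I\subset\p B_n$ is an infinite self-avoiding path that
starts in $I$ and otherwise lies outside $B_n$. Suppose that with positive
probability there are six arms from $\p B_n$, alternately plus and minus. Push
$h$ down at the origin until $B_n$ is all plus. This changes $h$ only in some
square $B_R\supset B_n$. Let $X$ be a finite connected subset of the new plus
cluster of the origin that contains all of its vertices in $B_R$. No plus path
outside $B_R$ joins two of the three plus arms, so $X$ is a trifurcation. Finite
modifications preserve positivity of probability, so the proposition follows.

We may therefore assume that almost surely there are no six alternating arms, for
any $n$, and seek a contradiction. Distinct infinite minus clusters are separated
by plus arms, so there are only finitely many of them.

We claim that for all $\eps,\Lambda>0$ and all large $n$ there is an arc
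$I\subset\p B_n$ with
\begin{equation}\label{arc}
\PP(\text{no plus arm from }I)\le e^{-\Lambda},\qquad
\PP(\text{some minus arm from }I)<\eps .
\end{equation}
Let $m(I)=-\log\PP(\text{no plus arm from }I)$. This function is subadditive by
positive association, it is bounded on single vertices by \eqref{minusbox}, and
$m(\p B_n)\to\infty$. So for large $n$ there are $2J$ disjoint arcs with
$m\ge\Lambda$, where $J=\lceil6/\eps\rceil$. Number them in cyclic order. If each
has a minus arm with probability at least $\eps$, then with probability at least
$\eps/2$ three of the even arcs have minus arms. All the odd arcs have plus arms
with probability at least $1-Je^{-\Lambda}$. For large $\Lambda$ this would give
six alternating arms, which proves the claim.

In the symmetric case a minus arm is at least as likely as a plus arm, so
\eqref{arc} is already a contradiction. We turn to the other case, in which
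$k>u\cdot v$.

\smallskip
\emph{Step 3: a lower bound for the mean of $\psi$.}
Now $\{h'-h\le-1\}$ has no infinite component. With $K'=K+4\kappa+|k|+1$, it
follows that $\{\psi<-K'\}$ has no infinite component, even when diagonals are
allowed. Let $H_N(x)$ be the event that every lattice path from $x$ to infinity
contains a minus vertex joined to $\p B_N$ by a minus path. We show that
\begin{equation}\label{mean}
\E\psi(x)\ge k-(k+K')\limsup_{N\to\infty}\PP(H_N(x)).
\end{equation}

Reveal $\tau_vh'$ and $h$ off the interior of $B_N$. Then repeatedly reveal all
the corners of any unit square in $B_N$ that has revealed corners of both signs,
or a revealed corner with $\psi<-K'$. The revealed set stays connected. Each
revealed minus vertex in $B_N$ is joined to $\p B_N$ by a minus path. Each
revealed vertex with $\psi<-K'$ is joined to $\p B_N$ through vertices of the same
kind, so the chance that $x$ is such a vertex tends to $0$.

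If $x$ is never revealed, it lies in a face of the graph spanned by the revealed
vertices. On the boundary of that face the sign is constant and $\psi\ge-K'$,
since otherwise the exploration would continue. By monotonicity, the conditional
mean of $\psi(x)$ is at least $k$ if that sign is plus, and at least $-K'$ if it
is minus. In the second case $H_N(x)$ occurs, as it does when $x$ is a revealed
minus vertex. Since $\psi(x)$ is integrable, \eqref{mean} follows.

\smallskip
\emph{Step 4: a square between two plus arms.}
Fix $\eps$ and $r$, and choose $\Lambda$ with $e^{-\Lambda}\le\eps^2c(r)$. Choose
$n$ and $I$ satisfying \eqref{arc}, with $n$ so large that every infinite minus
cluster meets $B_n$ with probability at least $1-\eps$. Then choose $n'>n+r$ so
large that, with probability at least $1-\eps$, no minus path runs from $I$ to
$\p B_{n'-r}$ without returning to $B_n$.

Let $z\in\p B_{n'}$. By \eqref{minusbox} and positive association, some plus arm
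from $I$ avoids $B_r(z)$ with probability at least $1-\eps^2$. Pass to the
universal cover of the exterior of $B_n$, and fix a lift $\tilde I$ of $I$. An arm
lifted so as to start in $\tilde I$ divides the cover into a left part and a right
part. For a lift $\tilde z$ of $z$, consider the two increasing events that some
plus arm from $\tilde I$ avoids $B_r(z)$ and has $\tilde z$ on its left, or on its
right. By positive association, one of them has probability at least $1-\eps$.

If $\tilde z$ is far enough to the right, the first event is impossible. Indeed,
the lifts of an arm are disjoint, and a shortest path from $\tilde z$ to the
boundary of the cover would have to cross more of them than it has vertices.
Likewise the second event is impossible far to the left. So there are two
neighboring positions at which different events have probability at least
$1-\eps$. Call one of them $\tilde z$. With probability at least $1-2\eps$, the
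square $B_{r-1}(\tilde z)$ lies to the right of one plus arm from $\tilde I$ and to
the left of another. The region between these arms meets the boundary of the cover
only in $\tilde I$.

Suppose that this event and the two events used to choose $n$ and $n'$ all occur,
and let $x\in B_{r-1}(z)$. From the lift of $x$, follow $\p B_{|x|_\infty}$ until it
meets one of the two arms, and then follow that arm. The finitely many minus
vertices on this route lie between the arms. If one of them were in an infinite
minus cluster, it would be joined to $B_n$, and hence to $I$, by a minus path of the
kind we have excluded. So $H_N(x)$ fails for large $N$, and \eqref{mean} gives
$$
\E\psi(x)\ge k-4\eps(k+K')\qquad\text{for all }x\in B_{r-1}(z).
$$
On the other hand $\E\psi(x)=\E[h(x+v)-h(x)]$. By telescoping and (F1), its average
over $B_{r-1}(z)$ tends to $u\cdot v$ as $r\to\infty$, uniformly in $z$. Since
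$u\cdot v<k$, this is a contradiction for small $\eps$ and large $r$.
\end{proof}

\begin{prop}\label{sparse}
For every $v\in\cL$ and $\eps>0$ there is an $L_0$ such that
$$
\sum_{x\in A}\bigl|\nu\bigl(h(x+v)-h(x)\bigr)-u\cdot v\bigr|\le\eps|A|
$$
for all $\nu\in\cG_u$ and all finite connected sets $A$ with $|A|\ge L_0$.
\end{prop}

\begin{proof}
Suppose that this fails for $\nu_n$ and $A_n$ with $|A_n|\to\infty$. For each $x$,
let $\bar x$ be a nearest point of $\cL$. Choose $x$ uniformly from $A_n$ and
translate $\nu_n$ so that $\bar x$ becomes the origin. Along a subsequence, these
random measures converge in law to a random member of $\cG_u$ that is not almost
surely $\mu_u$. Since $\mu_u$ is extremal, the mean $\bar\nu$ of the limit is not
$\mu_u$. By Lemma~\ref{dichotomy}, smooth measures have positive weight in the
extremal decomposition of $\bar\nu$. Each of them is the image of an extremal Gibbs
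measure.

Apply Proposition~\ref{trif} to these components. By countability there are
$v'\in\cL$, integers $k$ and $R$, and $\beta>0$ such that, averaged over the
components, the plus set $P=\{\tau_{v'}h'-h\ge k\}$ has a trifurcation inside $B_R$
with probability at least $2\beta$. Let $T_L(x)$ be the local event that, for some
connected $X\subset P\cap B_R(\bar x)$, three components of
$(P\cap B_{2L}(\bar x))\setminus X$ are adjacent to $X$ and reach
$\p B_{2L}(\bar x)$.

We now take $h'$ to be the result of resampling $h$ in a square $B_M(z)$. Under an
extremal Gibbs measure, the conditional law of $h'$ converges almost surely to that
measure as $M\to\infty$. By Fatou's lemma, for fixed $L$ and large $M$, the local
function
$$
\min_{z\in B_L}\PP\bigl(T_L(0)\,\big|\,h\bigr)
$$
has $\bar\nu$-mean greater than $\beta$. So for large $n$, the probabilities of
$T_L(x)$ under $\nu_n$ add up to at least $\beta|A_n|$ as $x$ ranges over $A_n$,
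however we assign to each $x$ a center $z\in B_L(\bar x)$.

Because $A_n$ is connected and large, it can be covered by $C|A_n|/L$ squares
$B_{L/4}(z)$. Use their centers, and fix one of them. A change of sign next to a
vertex $y$ confines $h(y)$ to $4\kappa+1$ values determined by $h'$. Its probability
is therefore at most $(4\kappa+1)\nu_n(a_\rho(y))$, provided that
$B_\rho(y)\subset B_M(z)$. By \eqref{average}, there is an $L'\in[L/2,L]$ such that
the expected number of sign changes on the boundary of $Q=B_{L'}(z)$ is $o(L)$,
uniformly in $n$, $z$, and large $M$.

Consider any disjoint family of sets $X$ that witness events $T_L(x)$ with
$x\in B_{L/4}(z)$. In $P\cap Q$, contract each of these sets and each maximal plus
arc of $\p Q$. Take a spanning forest, and prune it until all its leaves are arcs.
Each $X$ has degree at least three in what remains, so the number of sets is at most
the number of sign changes. Since each $X$ lies in $B_R(\bar x)$, the number of
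$x\in B_{L/4}(z)$ for which $T_L(x)$ occurs is at most $C(R)$ times as large. Summing
over the centers gives
$$
\beta|A_n|\le C(R)\,\frac{|A_n|}{L}\,o(L),
$$
which is false for large $L$.
\end{proof}

\section{Proof of the Liouville Theorem}\label{noisesec}

By Lemma~\ref{dichotomy}, it remains to show that $\cG_u$ has no smooth member.
Suppose then that $\nu$ is a Gibbs measure whose image lies in $\cG_u$, and let $h$
be a sample. We shall prove that
\begin{equation}\label{goal}
\nu\bigl(h(v)\ge a\bigr)\le\nu\bigl(h(0)+\lceil u\cdot v\rceil+2\ge a\bigr)
\qquad\text{for all }v\in\cL,\ a\in\Z .
\end{equation}

Fix $v$ and $a$. Let $t>0$ be small and put $R=t^{-10}$. In this section $o(1)$
refers to the limit $t\to0$. For boundary heights $b$ on $\p B_{2R}$ and a real
function $y$ on $B_{2R}$, let $\PP^{b,y}$ be the measure
$\gamma_{B_{2R}}(\cdot\,|\,b)$ reweighted by
$\prod_x\exp(-t(h(x)-y(x))^2/2)$. Put
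$$
q(b,y)=\PP^{b,y}\bigl(h(0)\ge a\bigr),
$$
and write $\chi$ for the indicator of the event $h(0)\ge a$. Let the $\xi(x)$ be
independent centered Gaussian variables of variance $1/t$, independent of $h$. Then
$\PP^{h,h+\xi}$ is the conditional law of $h$, given its boundary heights and the
observations $h+\xi$. In particular
\begin{equation}\label{bayes}
\E\,q(h+m,h+m+\xi)=\nu(h(0)+m\ge a),\qquad
\E\,q(\tau_vh,\tau_vh+\xi)=\nu(h(v)\ge a)
\end{equation}
for every integer $m$.

Our first lemma says that raising the observations by $1$ outweighs any bounded change
far from the origin.

\begin{lem}\label{forget}
Fix an integer $K$. Let $(b_1,y_1)$ and $(b_2,y_2)$ be random data, each everywhere
within $K$ of $(h,h+\xi)$, with $y_1\le y_2-1$ on $B_R$. Then
$\E\,q(b_1,y_1)\le\E\,q(b_2,y_2)+o(1)$, uniformly over such data.
\end{lem}

\begin{proof}
Given the data, sample $h_1$ and $h_2$ independently from the two measures, and let
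$\mathcal C$ be the $0$-cluster of the origin. Put $\rho=t^{-2}$. Call the pair
\emph{regular} if $|h_i-y_i|\le1/t$ everywhere, and $h_1$ is $(s/2)$-flat on $B_\rho(x)$
for every $x\in B_R$. Each $h_i$ can be coupled to within $K$ of a sample from
$\PP^{h,h+\xi}$. That sample and $h+\xi$ have the same joint law as $h$ and $h+\xi$. By
(F1) and Gaussian tail bounds, the pair is regular with probability $1-o(1)$.

If $\psi>0$ on a union $A\subset B_R$ of $0$-clusters, then reflecting $A$ multiplies the
weight by
\begin{equation}\label{gain}
\exp\Bigl(t\sum_{x\in A}\psi(x)\bigl(y_2(x)-y_1(x)\bigr)\Bigr)\ge e^{t|A|}.
\end{equation}
So the event $\mathcal C\subset B_R$ contributes at most $0$ to
$\E[\chi(h_1)-\chi(h_2)]$. It is enough to bound, for fixed data, the probability that
the pair is regular, $\psi(0)>0$, and $\mathcal C\not\subset B_R$.

On this event let $n_j=|\mathcal C\cap B_j|$. Since $(1+t^7)^{R/(10\rho)}$ exceeds $|B_R|$,
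there is a $j\in[R/4,R/2]$ with $n_{j+2\rho}\le(1+t^7)n_j$. Put $n=n_j$, which is at least
$R/4$. The set $\Sigma=\mathcal C\cap\p B_{j+2\rho}$ has at most $t^7n$ vertices. Push $h_1$
down by $\lceil3/t\rceil$ at every vertex of $\Sigma$, taking the minimum of the results.
Now $\psi\le0$ on $\Sigma$. The change is confined to $S=\bigcup_{x\in\Sigma}B_\rho(x)$,
which misses $B_j$ and has at most $Ct^3n$ vertices. On each edge meeting $S$, reset $m_e$
to its largest possible value. The non-zero edge weights take finitely many values, and
each Gaussian factor changes by at most $e^{C/t}$. So the total weight has been multiplied
by at least $e^{-Ct^2n}$.

Let $xx'$ be an edge with $x\in\mathcal C$ and $x'\notin\mathcal C$, and suppose that $\psi$
is still positive at both ends. The edge was $0$-free, so $h_1(x')-h_2(x)$ and
$h_2(x')-h_1(x)$ were allowed increments. They remain allowed, because at both ends the new
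$h_1$ lies between $h_2$ and the old $h_1$. By our choice of bounds, the edge is still
$0$-free.

Thus the union $A$ of the new $0$-clusters that meet $\mathcal C\cap B_j$ is contained in
$\mathcal C$. It cannot cross $\p B_{j+2\rho}$, so it lies in $B_R$. Reflect $A$. By
\eqref{gain}, this gains a factor of at least $e^{tn}$.

Every cluster in $A$ contains a vertex next to $S$, as one sees by following an old path in
$\mathcal C$ towards $\Sigma$. To undo the whole operation it is therefore enough to know
$\Sigma$, the vertices of $A$ next to $S$, the changes made to the heights in $S$, and the old
bounds there. Given $j$ and $n$, there are at most $e^{Ct^2n}$ possibilities. The probability
in question is at most
$$
\sum_{j\le R}\ \sum_{n\ge R/4}e^{-tn+Ct^2n}=o(1).\qedhere
$$
\end{proof}

Next we interpolate between observing $h+u\cdot v$ and observing $\tau_vh$. Let $b$ be the
restriction of $\tau_vh$ to $\p B_{2R}$. Let $d=\tau_vh-h-u\cdot v$ on $B_R$, and $d=0$
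elsewhere. For $0\le\lambda\le1$ put
$$
y_\lambda=\tau_vh-(1-\lambda)d+\xi,\qquad
d_\lambda(x)=\E\bigl[d(x)\,\big|\,b,y_\lambda\bigr].
$$

\begin{lem}\label{posterior}
For each $\eps>0$ there is an $L$ such that, with probability $1-o(1)$ uniformly in $\lambda$,
every finite connected set $A$ with $|A|\ge L$ satisfies
$\sum_{x\in A}|d_\lambda(x)|\le\eps|A|$.
\end{lem}

\begin{proof}
Take $L$ from Proposition~\ref{sparse}, applied with $\eps/4$. By pruning a spanning tree, we
can split $A$ into connected pieces with between $L$ and $4L$ vertices. So we may assume that
$|A|\le4L$ and that $A$ contains a vertex $z\in B_R$. Put $\ell=t^{-1/10}$ and $B=B_\ell(z)$. By
(F2) and Proposition~\ref{sparse}, there is an $\eta>0$ such that, for small $t$,
$$
\sum_{x\in A}\bigl|\gamma_B\bigl(d(x)\,\big|\,h\bigr)\bigr|\le\frac\eps2|A|
$$
whenever $h$ is $\eta$-flat on $\p B$.

Let $G$ be the event that this flatness holds for all $z\in B_R$ and that $|\xi|\le t^{-3/5}$ on
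$B_{2R}$. By (F1), $\PP(G)=1-o(1)$. Condition on $y_\lambda$ and on the heights off the interior
of $B$, which determine $b$. The conditional law of $h$ is $\gamma_B(\cdot\,|\,h)$ reweighted by
the Gaussian likelihood of $y_\lambda$. On $G$, the logarithm of that likelihood varies by at most
$Ct\ell^2(\ell t^{-3/5}+\ell^2)=o(1)$. So on $G$ the displayed bound holds for this conditional
law, with $3\eps/4$ in place of $\eps/2$. Averaging over the heights outside $B$ gives
$$
\sum_{x\in A}|d_\lambda(x)|\le
\Bigl(\frac{3\eps}4+C\,\PP\bigl(G^c\,\big|\,b,y_\lambda\bigr)\Bigr)|A|,
$$
and Markov's inequality finishes the proof.
\end{proof}

\begin{lem}\label{interpolate}
We have $\displaystyle\int_0^1\E\bigl[q(b,y_1+\theta)-q(b,y_0+\theta)\bigr]\,d\theta=o(1)$.
\end{lem}

\begin{proof}
Let $g(x)\ge0$ be the covariance of $\chi$ and $h(x)$ under $\PP^{b,y_\lambda+\theta}$. The
derivative of $q$ with respect to the observation at $x$ is $tg(x)$, which is a function of $b$,
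$y_\lambda$, and $\theta$. Hence
\begin{equation}\label{derivs}
\frac{\p}{\p\lambda}\,\E\,q(b,y_\lambda+\theta)=\E\sum_xtg(x)d_\lambda(x),
\qquad\int_0^1\sum_xtg(x)\,d\theta\le1 .
\end{equation}

Take two independent samples $h_1,h_2$ from $\PP^{b,y_\lambda+\theta}$. Let $\mathcal C$ be the
$0$-cluster of the origin, and put $w=|\psi|\one_{\mathcal C}$. Reflecting $\mathcal C$ preserves
the measure, so
$$
g(x)=\tfrac12\E\bigl[(\chi(h_1)-\chi(h_2))\psi(x)\bigr]
=\tfrac12\E\bigl[|\chi(h_1)-\chi(h_2)|\,w(x)\bigr].
$$
The function $w$ is integer-valued and has connected support. It changes by at most $2\kappa$ along
each edge, because no edge at a vertex with $|\psi|>2\kappa$ is $0$-free.

Fix $\eps$, take $L$ from Lemma~\ref{posterior}, and put $M=8\kappa L$. Suppose that the conclusion
of that lemma holds both for $\eps$ and for $\eps/M$. Partition $\Z^2$ into $L\times L$ blocks. On a
block where $w$ reaches $M$, its values are within a factor of $2$ of each other. Such blocks
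contribute at most $2\eps\sum w$ to $\sum w|d_\lambda|$. The other blocks contribute at most
$M\sum_{\mathcal C}|d_\lambda|\le\eps\sum w+C(\eps)$. Therefore
$$
\sum_xg(x)|d_\lambda(x)|\le3\eps\sum_xg(x)+C(\eps).
$$
On the exceptional event, which has probability $o(1)$ and does not depend on $\theta$, we use
$|d_\lambda|\le C$. Integrating \eqref{derivs} over $\theta$ and $\lambda$ bounds the quantity in
the lemma by $3\eps+tC(\eps)+o(1)$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}]
Put $m=\lceil u\cdot v\rceil+2$. For $0\le\theta\le1$ we have $y_0+\theta\le h+m+\xi-1$ on $B_R$.
Using \eqref{bayes}, monotonicity, and Lemmas~\ref{interpolate} and~\ref{forget} in turn,
\begin{align*}
\nu(h(v)\ge a)=\E\,q(b,y_1)&\le\int_0^1\E\,q(b,y_1+\theta)\,d\theta\\
&=\int_0^1\E\,q(b,y_0+\theta)\,d\theta+o(1)\\
&\le\E\,q(h+m,h+m+\xi)+o(1).
\end{align*}
Letting $t\to0$ proves \eqref{goal}. The same argument applies to $-h$, in the model with the signs
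of the increments reversed. So there is an integer $M$ such that
$\nu(|h(v)-u\cdot v|\le M)\ge1/2$ for every $v\in\cL$. But this probability is at most
$(2M+1)\nu(a_\rho(v))$ for every $\rho$, which contradicts \eqref{average}.

Thus $\cG_u$ has no smooth member. By Lemma~\ref{dichotomy} its only extremal member is $\mu_u$.
\end{proof}

\section{Overview of the Remaining Sections}

It remains to prove Theorem~\ref{tilt}. From now on $u$ need not be rough. Of the results proved so
far, we use only Lemmas~\ref{torus}, \ref{tworef}, and~\ref{convex}, which do not depend on (F1) or
(F2).

We compare $h$ with an independent sample $h'$ from $\mu_p$, where $p\ne u$. On a large scale,
$h-h'$ increases in the direction $u-p$. In Section~\ref{defectsec} we use the strict convexity of
$\sigma$ to obtain an estimate that rules out a long level line across which $h-h'$ decreases. In
Section~\ref{tiltsec} we suppose that $h$ has the wrong tilt between two nearby points. A level set
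must then wind around one of the points, in one sense or the other. The sense cannot change as $p$
moves along a chord of $\cN$, and yet the two ends of the chord force opposite senses.

\section{Partition Functions with Defects}\label{defectsec}

Let $R\subset B_{3N/4}$ be a rectangle and let $U$ be an arc of $\p R$. Two edges of $\p R$ join $U$
to its complement. Let $F$ and $F'$ be the faces just outside $R$ along those edges, identified with
their centers. A dual path from $F$ to $F'$ through $R$ has $U$ on one side. Let $w$ be the vector
$F'-F$ rotated through a right angle towards that side.

\begin{prop}\label{defect}
For each $\eta>0$ there are $\eps,c>0$ such that the following holds for large $N$. Let $h$ be a
random height function on $B_N$ with $\eps$-flat boundary heights. Let $h'$ have law $\mu_p$, where
$p\in\cN$ and $|u-p|\ge\eta$, and put $\mathbf n=(u-p)/|u-p|$. If $|w|\ge N/4$ and
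$\hat w=w/|w|$ is within $\eps$ of $\mathbf n$, then
$$
\E\,\frac{Z_R(h+\one_U)}{Z_R(h)}\cdot\E\,\frac{Z_R(h'-\one_U)}{Z_R(h')}\le e^{-cN}.
$$
\end{prop}

Fix a small $\delta>0$, depending only on the model, $u$, and $\eta$. In this section $o(1)$ denotes
an error that tends to $0$ as $\eps\to0$ and $N\to\infty$, uniformly in the other data, unless we say
otherwise.

Let $\alpha$ be the form equal to $\nabla\one_U$ on the edges of $R$, and to $0$ elsewhere. Up to
adding a gradient, which does not change $Z(\alpha)$, it is a unit step across a dual path from $F$ to
$F'$, rising in the direction $w$. We call the circulation of a form around a face its \emph{charge}
there. Thus $\alpha$ has opposite unit charges at $F$ and $F'$, and no others.

We shall bound partition functions from below in the following way. Construct one admissible
configuration, freeze it on a coarse grid, and apply (S2) in each grid square where it is within a
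bounded distance of a plane. The other squares cost at most a constant factor per vertex.

\begin{lem}\label{boxdefect}
The logarithm of the first expectation in Proposition~\ref{defect} is at most
$$
-|w|\,\frac{\sigma(u)-\sigma(u-\delta\mathbf n)}{\delta}+o(N).
$$
\end{lem}

\begin{proof}
Summing over the heights outside $R$ shows that the expectation is at most $Z(\alpha)/Z(0)$, computed
in $B_N$. Fix a small $\theta>0$, and put $\rho=\theta N$ and $J=\lfloor\delta\rho\rfloor$.

We first move the charges. Let $\omega=\nabla h+\alpha$ be an admissible form, with charge $+1$ at $F$,
say. A charge can be moved to a neighboring face by lowering $\omega$ on the common edge, provided that
$\omega$ is not at its lower bound there. Let $A_j$ be the set of faces that can be reached from $F$ by a
path of at most $j\le\rho$ such moves. Summing over the positively oriented boundary of $A_j$,
$$
\sum(\omega_{xy}+D_{yx})=1+\sum\bigl(\phi_u(y)-\phi_u(x)+D_{yx}\bigr)\ge s\,|\p A_j| .
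$$
Each term on the left lies in $[0,2\kappa]$, so a fixed fraction of the boundary edges allow a move. Hence
$|A_{j+1}|\ge|A_j|+c|A_j|^{1/2}$, and $|A_\rho|\ge c\rho^2$. The same holds at $F'$.

Given fewer than $c\rho^2$ forbidden faces near each of $F$ and $F'$, we can therefore move both charges to
faces that are not forbidden, in at most $\rho$ steps each. This changes the weight by a factor of at most
$e^{C\rho}$, and there are at most $e^{C\rho}$ choices of paths. We use this $J$ times, forbidding faces whose
first coordinate is within $1/s$ of that of an earlier choice; this is permitted when $\delta$ is small. We
obtain forms $\alpha_1,\dots,\alpha_J$, each with one charge within $\rho$ of $F$ and the other within $\rho$
of $F'$, such that $Z(\alpha_i)\ge e^{-C\rho}Z(\alpha)$. By Lemma~\ref{convex},
\begin{equation}\label{amplify}
\Bigl(\frac{Z(\alpha)}{Z(0)}\Bigr)^{J}\le e^{C\rho J}\,
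\frac{Z(0)}{Z(-\alpha_1-\dots-\alpha_J)} .
\end{equation}

To bound the last denominator, let $g(z)=\min(J,\max(0,\delta\,(z-F)\cdot\hat w))$. Let $\omega_0$ equal
$\nabla\phi_u-\nabla g$ on the edges between the two lines through $F$ and $F'$ parallel to $w$, and
$\nabla\phi_u$ on all other edges. This real form is admissible if $\delta\le s$. Its charges lie within
$2\rho$ of $F$ or $F'$, and their totals there are those of $-J\alpha$.

In the square of radius $4\rho$ about $F$, we replace $\omega_0$ by an admissible form with the same boundary
values and with the charges of $-\sum\alpha_i$. We check the extension criterion. A simple cycle enclosing one
charge has $\sum D\ge1$. One enclosing $m\ge2$ charges has length at least $2(m-1)/s$, so it has $\sum D\ge m$
by \eqref{slack}. A path between two boundary points that is shorter than $\rho$ stays away from all the
charges, and $\omega_0$ shows that it satisfies the criterion. Along a longer path, the required increment
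differs from that of $\phi_u$ by at most $CJ\le s\rho$, so \eqref{slack} applies again. We do the same at $F'$.

Finally, we connect this configuration to the given boundary heights in a collar of width $C\eps N$, and take
integer parts. Outside the collar and the two squares, it has tilt $u-\delta\hat w$ on a band of length $|w|$ and
width $J/\delta$, and tilt $u$ elsewhere. Using (S2) for both partition functions,
$$
\log\frac{Z(0)}{Z(-\sum\alpha_i)}\le
\frac{|w|J}{\delta}\bigl(\sigma(u-\delta\hat w)-\sigma(u)\bigr)+C\rho^2+o(N^2).
$$
Substitute this into \eqref{amplify} and divide by $J$. The error is $C\theta N/\delta+o(N)$, and $\theta$ was
arbitrary.
\end{proof}

The argument just given is not uniform near $\p\cN$. For $h'$ we use translation invariance instead of moving
the charges.

\begin{lem}\label{torusdefect}
The logarithm of the second expectation in Proposition~\ref{defect} is at most
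$$
|w|\,\frac{\sigma(u-\delta\mathbf n)-\sigma(u-2\delta\mathbf n)}{\delta}+o(N).
$$
\end{lem}

\begin{proof}
Choose $v_1\in\cL$ within a bounded distance of $F'-F$. Choose $v_2\in\cL$ with component $\sqrt N+O(1)$ along
$v_1$ and component $1/\delta'$ perpendicular to $v_1$, where $\delta/2\le\delta'\le\delta$. Distinct points of the
lattice $\Gamma=\Z v_1+\Z v_2$ are at least $c\sqrt N$ apart.

Work on tori of side $L\to\infty$ with $L\Z^2\subset\Gamma$ and with tilts $p_L\to p$. By Lemma~\ref{torus}, the
expectation is at most the upper limit of $Z(-\alpha)/Z(0)$. Let $\beta$ be the sum of the $J=L^2\delta'/|v_1|$
translates of $\alpha$ by $\Gamma$. By Lemma~\ref{convex},
$$
\bigl(Z(-\alpha)/Z(0)\bigr)^J\le Z(0)/Z(\beta).
$$
By the torus version of \eqref{azuma}, most of $Z(0)$ comes from configurations within $o(L)$ of a plane. Cutting
the torus open and applying (S2), we get $\limsup L^{-2}\log Z(0)\le-\sigma(p)$.

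Write $\alpha$, up to a gradient, as a unit step across a dual path from $F$ to $F+v_1$, plus a unit step across a
dual path of bounded length. The translates of the first part join up into parallel closed curves at spacing
$1/\delta'$. Their only effect is to change the tilt of the torus to $p_L+\delta'\mathbf n+o(1)$. Since $\mathbf n$
points from $p$ towards $u$, this tilt lies in a compact subset of $\cN$ that does not depend on $p$.

Start from the function $\phi$ for that tilt. It can be repaired within a bounded distance of each of the short
steps. Indeed, a simple cycle there encloses a net charge of at most $1$ in absolute value, and a path that reaches
the step from far enough away has room to spare by \eqref{slack}. The repairs meet a fraction $o(1)$ of the squares
in a grid of mesh $N^{1/4}$. Hence $L^{-2}\log Z(\beta)\ge-\sigma(p+\delta'\mathbf n)-o(1)$ for large $L$.

The logarithm of the expectation is therefore at most
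$$
|v_1|\,\frac{\sigma(p+\delta'\mathbf n)-\sigma(p)}{\delta'}+o(N).
$$
We have $|v_1|=|w|+O(1)$. If $3\delta\le\eta$, convexity of $\sigma$ along the segment from $p$ to $u$ gives the
stated bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{defect}]
Add the two bounds. By strict convexity, $\sigma(u)-2\sigma(u-\delta\mathbf n)+\sigma(u-2\delta\mathbf n)$ has a
positive minimum over unit vectors $\mathbf n$.
\end{proof}

\section{Proof of Theorem~\ref{tilt}}\label{tiltsec}

We may center the squares at the origin, since the model has only finitely many translates. We may also assume that
$\eta<1$ and that the closed disk of radius $\eta$ about $u$ lies in $\cN$. Let $h$ be a random height function on
$B_N$ with $\eps$-flat boundary heights. Let $h'$ be an independent sample from $\mu_p$, where $|u-p|\ge\eta/10$, and
put $\psi=h-h'$. All paths in this section are lattice paths in $B_N$.

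\begin{lem}\label{noreverse}
For small $\eps$ there is a $c>0$, independent of $p$, such that for large $N$ the following holds with probability at
least $1-e^{-cN}$. Whenever $x\in B_{\eps N}$, $|k-\psi(x)|\le\eps N$, and $x$ is joined to $\p B_N$ in $\{\psi>k\}$,
the vertex $x$ is joined in $\{\psi>k\}$ to every $z\in B_N$ with $(u-p)\cdot z\ge\eta N/40$.
\end{lem}

\begin{proof}
By Lemma~\ref{torus}, we may assume that $\psi$ is within $C\eps N$ of a plane of tilt $u-p$. There is then a strip
$|(u-p)\cdot z|\le C\eps N$ such that $\psi>k$ on one side of it and $\psi<k$ on the other. The vertices on the
positive side form a connected set, which contains all the points $z$ in the statement. Suppose that the larger
coordinate of $u-p$ in absolute value is the second, and that it is positive; the other cases are the same.

If $x$ is not joined to the positive side, then its path to $\p B_N$ stays in the strip. It therefore crosses one of
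the rectangles
$$
R=\{z:N/4\le\pm z_1\le N/2,\ |z_2|\le3N/4\}
$$
between its vertical sides. The top of $R$ is on the positive side, and the bottom is on the negative side. Remove from
$R$ the component of $R\cap\{\psi>k\}$ that contains the crossing, and let $T$ be the remaining component that contains
the top. Both $T$ and $R\setminus T$ are connected, so $U=T\cap\p R$ is an arc. It contains the top and misses the
bottom.

Every edge of $R$ entering $T$ goes from $\{\psi>k\}$ to $\{\psi\le k\}$. In particular the two ends of $U$ lie in the
strip, one on each vertical side. So $|w|\ge N/4$, and $\hat w$ is within $C\eps$ of $\mathbf n$. Condition on the heights
on $\p R$, and apply Lemma~\ref{tworef} and then Proposition~\ref{defect}. There are only polynomially many choices of $R$,
$U$, and $k$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tilt}]
We may assume that $r$ is large. Fix $x,y\in B_r$ and integers $i,j$ with $j-i\le u\cdot(y-x)-\eta r$, and let $\Omega$ be the
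event that $h(x)=i$ and $h(y)=j$. We shall show that
\begin{equation}\label{pair}
\PP(\Omega)\le100\,\vartheta,\qquad\text{where }
\vartheta=2e^{-cr}\bigl(\PP(h(x)=i)+\PP(h(y)=j)\bigr)+e^{-cN}.
\end{equation}
There are $O(N)$ possible values of $i$ and $O(r)$ possible values of $j-i$. Summing \eqref{pair} over these, and over ordered
pairs $x,y$, proves the theorem.

The event $\Omega$ is empty unless $|y-x|\ge c\eta r$. Let $e=(y-x)/|y-x|$, and let $e^\perp$ be a unit vector perpendicular to
it. Let $p$ range over the chord of $\cN$ consisting of the points
$$
p(\beta)=u-\frac{\eta}{10}\,e+\beta e^\perp .
$$
Since $|y-x|<3r$, we have $j-i\le p\cdot(y-x)-0.7\eta r$. Normalize $h'$ by $h'(x)=0$, and put $k=i-\lceil0.3\eta r\rceil$. Call
$h'$ \emph{typical} if $|h'(y)-h'(x)-p\cdot(y-x)|<0.1\eta r$. By \eqref{azuma}, this fails with probability at most $e^{-cr}$. If
$\Omega$ occurs and $h'$ is typical, then
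\begin{equation}\label{margin}
\psi(x)\ge k+\eta r/4\qquad\text{and}\qquad\psi(y)\le k-\eta r/4 .
\end{equation}

Suppose in addition that $y$ is not joined to $\p B_N$ in $\{\psi<k\}$. Then its $k$-cluster misses both $\p B_N$ and $x$, and we
reflect it. This leaves $h(x)$ equal to $i$ and, by \eqref{margin}, makes $h'$ atypical. The map is injective and preserves weight,
and $h$ and $h'$ are independent. So this case has probability at most $e^{-cr}\PP(h(x)=i)$.

If instead $x$ is not joined to $\p B_N$ in $\{\psi>k\}$, we reflect the $k$-cluster of $x$. This map is also injective when $h'$ is
taken modulo constants, because the normalization can be recovered from the new value $h'(x)=i-k$. This case has probability at most
$e^{-cr}\PP(h(y)=j)$.

Let $z$ be a vertex nearest to $y+Ne/2$, so that $(u-p)\cdot z\ge\eta N/40$. By Lemma~\ref{noreverse}, outside a subset of $\Omega$ of
probability at most $\vartheta$, the sample $h'$ is typical, $x$ is joined to $z$ in $\{\psi>k\}$, and $y$ is joined to $\p B_N$ in
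$\{\psi<k\}$.

Along a path from $x$ to $z$ that avoids $y$, the total change of argument about $y$ is close to an odd multiple of $\pi$. Let $A_+$ and
$A_-$ be the events that $\{\psi>k\}$ contains such a path with a positive change and with a negative change, respectively. If both occur,
then $\{\psi>k\}$ contains a closed curve winding around $y$, and $y$ cannot be joined to $\p B_N$ in $\{\psi<k\}$.

Suppose that \eqref{pair} is false. Then for every $\beta$,
$$
\PP(A_+\cup A_-\,|\,\Omega)\ge0.99,\qquad\PP(A_+\cap A_-\,|\,\Omega)\le0.01 .
$$
Both events are increasing in $\psi$. Given $\Omega$, the function $\psi$ is positively associated, by monotonicity and Lemma~\ref{torus}. So
the product of their conditional probabilities is at most $0.01$. One of the two probabilities is thus at least $0.49$, and the other is at
most $0.03$. They are continuous in $\beta$ by Lemma~\ref{torus}, so the same event is the likelier one for all $\beta$.

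Now let $\beta$ increase to the end $\beta_*$ of the chord, with $N$ fixed. Some simple cycle of $\Z^2/\cL$, with displacement $w_*$, has
$\sum D=p(\beta_*)\cdot w_*$. Applying \eqref{slack} to $p(0)$ shows that $w_*\cdot e^\perp\ge c$. Lift the cycle to an infinite periodic path
that starts within a bounded distance of $y$. Over one period, the increment of $h'$ falls short of $\sum D$ by $(p(\beta_*)-p(\beta))\cdot w_*$
on average, and this tends to $0$. So with probability tending to $1$, the increment of $h'$ equals $D$ on every edge of the path in $B_N$. Then
$\psi$ does not increase along the path.

When \eqref{margin} holds, this gives a path in $\{\psi<k\}$ from $y$ to $\p B_N$ that stays within a bounded distance of the ray from $y$ in the
direction $w_*$. Every path from $x$ to $z$ that avoids it has the same winding about $y$ as a curve passing on the $-e^\perp$ side of $y$. Hence the
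event $A_\pm$ corresponding to that side is the likelier one when $\beta$ is near $\beta_*$. At the other end of the chord, the same argument selects
the opposite event. This contradiction proves \eqref{pair}.
\end{proof}

\section{Conjectures and Open Problems}

Theorem~\ref{main} says nothing about the finitely many non-extremal tilts at which $\mu_u$ may be smooth. Theorem~\ref{tilt} holds at those tilts, but
the proof of Theorem~\ref{liouville} ends by contradicting roughness, so a different argument is needed.

\begin{conj}
The equality $\cG_u=\{\mu_u\}$ holds for every $u\in\cN$.
\end{conj}

We used bounded increments to know that a translation changes the boundary heights by a bounded amount. This restriction seems to belong to the method.

\begin{conj}
Theorems~\ref{main} and~\ref{liouville} hold for the unrestricted solid-on-solid and discrete Gaussian models.
\end{conj}

Our compactness arguments give no rate of convergence. They also give only qualitative information about fluctuations: since $\mu_u(a_\rho(0))\to0$,
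Theorem~\ref{main} implies that $\max_j\PP(h_n(x_n)=j)\to0$.

\begin{prob}
For a general convex model, do the fluctuations about the limit shape converge to a Gaussian free field in the region where the tilt is rough?
\end{prob}

\end{document}
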